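\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\GL}{GL}
\newcommand{\C}{\mathcal{C}}
\newcommand{\FD}{\mathcal{F}(\Delta)}
\newcommand{\Lmod}{\Lambda\text{-}\mathrm{mod}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title{\bf Auslander--Reiten components of tame algebras\\
and of tame categories of filtered modules}
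\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that every regular Auslander--Reiten component of a tame finite-dimensional algebra over an algebraically closed field is a stable tube or has the form $\ZZ A_\infty^\infty$ or $\ZZ D_\infty$. In particular, an algebra with a component $\ZZ A_\infty$ is wild. The same holds for the category of modules filtered by the standard modules of a quasi-hereditary algebra. The proof attaches a subspace problem to each indecomposable module and counts parameters with a generic nilpotent endomorphism. This bounds the effect of the Auslander--Reiten translation by a constant which does not depend on the module.
\end{abstract}

\section{Introduction}

Throughout, $k$ is an algebraically closed field and $\Lambda$ is a finite-dimensional $k$-algebra, which we may assume to be basic. We write $\Lmod$ for the category of finite-dimensional left $\Lambda$-modules, and we abbreviate
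$$[M,N]=\dim\Hom_\Lambda(M,N),\qquad [M,N]^1=\dim\Ext^1_\Lambda(M,N).$$
Dimensions, tensor products and duals $V^*$ are taken over $k$.

\begin{definition}\label{D:C}
The letter $\C$ denotes either of the following categories.
\begin{enumerate}
\item The category $\Lmod$, where $\Lambda$ is arbitrary.
\item The category $\FD$ of $\Delta$-filtered modules, where $\Lambda$ is quasi-hereditary with homological system of standard modules $(\mathcal P,\leq,\{\Delta_i\}_{i\in\mathcal P})$. As in \cite{BPS1}, the order is linear.
\end{enumerate}
We call $\C$ \emph{tame} if, for each $d$, all but finitely many isoclasses of $d$-dimensional indecomposables of $\C$ occur in finitely many algebraic families of modules, each parametrized by an open subset of the affine line. Finite type is included. If $\C$ is not tame, then it is wild, by \cite{D} and \cite{BPS2}(1.3).
\end{definition}

\begin{remark}\label{R:known}
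We will use the following known results.
\begin{enumerate}
\item The category $\C$ contains the projectives and is closed under extensions, direct summands and kernels of epimorphisms. Every module has a right $\C$-approximation, and $\C$ has almost split sequences, see \cite{R2}. We denote by $\tau$ the translation \emph{of $\C$}, with value $0$ for $\tau$ or $\tau^{-1}$ where they are undefined. For $X,M\in\C$, with $X$ indecomposable, there is an isomorphism
$$\Ext^1_\Lambda(M,X)\cong\underline{\Hom}_\Lambda(\tau^{-1}X,M)^*,$$
natural in $M$, see \cite{ARS} and \cite{INP}. The underline means modulo the maps factoring through projectives.
\item If $\C$ is tame, then in each dimension only finitely many isoclasses of indecomposables $X\in\C$ satisfy $\tau X\not\cong X$. This is \cite{CB}, Theorem D, for $\Lmod$, and \cite{BPS2}(1.4) for $\FD$.
\item A component of the Auslander--Reiten quiver of $\C$ is \emph{regular} if it contains no Ext-projective and no Ext-injective module. All but finitely many components are regular. A regular component is a stable tube or has the form $\ZZ Q$, for a connected locally finite quiver $Q$ without oriented cycles, see \cite{HPR}, \cite{Z} and \cite{L}.
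\end{enumerate}
\end{remark}

Koenig, K\"ulshammer and Ovsienko described $\FD$ as the module category of a bocs in \cite{KKO}. Bautista, P\'erez and Salmer\'on extended this description to homological systems in \cite{BPS1}, and in \cite{BPS2} they used it to carry over to $\FD$ the theorems of Drozd and Crawley-Boevey. The reductions behind these theorems treat modules of bounded dimension, and they leave finitely many exceptions in each dimension. A component which is not a homogeneous tube consists entirely of exceptions, and its shape is not determined in this way.

It has long been expected that, for a tame algebra, the only graphs $Q$ occurring in (\ref{R:known})(3) are $A_\infty^\infty$ and $D_\infty$. In particular, the shape $\ZZ A_\infty$, which is that of the regular components of wild hereditary algebras, should force wildness. This is known for special classes, such as string algebras \cite{BR} and blocks of group algebras \cite{E1}, \cite{E2}; for clans, see \cite{GP}. Recently, Chen, Chen, Wen and Xia \cite{CCWX} proved that the property in (\ref{R:known})(2) characterizes the tame algebras, which again says nothing on the shape of the remaining components.

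In this paper we prove the expected statement for all tame algebras, and for all tame categories $\FD$ as in (\ref{D:C}):
\begin{quote}
\emph{If $\C$ is tame, then each regular component of its Auslander--Reiten quiver is a stable tube or has the form $\ZZ A_\infty^\infty$ or $\ZZ D_\infty$.}
\end{quote}
The article is arranged as follows.

Section 2 contains the main idea, which belongs to linear algebra. In a subspace problem with few parameters, an indecomposable subspace $K\subseteq V$ satisfies $|\dim V-2\dim K|\leq4$, see (\ref{P:half}). Counting parameters through pairs formed by an object and an endomorphism goes back to Kac \cite{K}; see also Geiss \cite{G} and, for the stratification by Jordan types, Hua \cite{H}. This count bounds a sum of squares. We then use that the ranks of generic blow-ups are divisible by the size of the blow-up, an observation of Ivanyos, Qiao and Subrahmanyam \cite{IQS}. It makes the numbers which are squared integers, and so it bounds their sum.

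In section 3 we construct subspace problems inside $\C$. The reduction of modules to subspaces is classical, see \cite{GNRSV}. The difficulty here is to recover the subspace from the module without losing indecomposability.

In section 4 we obtain uniform bounds for the translation. For instance, if $\Lambda$ is tame and $S$ is a simple module without self-extensions, then
$$\big|\,[\tau^{-1}X,S]-[X,S]\,\big|\leq4$$
for every indecomposable $X$, see (\ref{T:top}). The local algebras need a separate argument, in which we quote Ringel's list \cite{R1}.

In the last section we show that dimensions grow at most linearly along $\tau$-orbits, see (\ref{T:growth}), and we prove the main theorem (\ref{T:main}).

\section{Subspaces and nilpotent endomorphisms}

All vector spaces and algebras in this section are finite-dimensional.

\begin{notation}
The \emph{type} of a nilpotent operator $\nu$ on $V$ is the non-increasing sequence $a_i=\dim\Ker\nu^i-\dim\Ker\nu^{i-1}$, for $i\geq1$. Its sum is $\dim V$. If $T$ and $V$ are nilpotent $k[x]$-modules of types $(t_i)$ and $(a_i)$, then
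$\dim\Hom_{k[x]}(T,V)=\sum_it_ia_i$. Moreover, $T$ embeds in $V$ iff $T$ is a quotient of $V$, iff $t_i\leq a_i$ for all $i$.
\end{notation}

\begin{lemma}\label{L:stable}
Let $\nu$ be nilpotent of type $(a_i)$ on $V$, and let $(t_i)$ be a type with $t_i\leq a_i$ for all $i$.
\begin{enumerate}
\item The $\nu$-stable subspaces $U$ of type $(t_i)$ form an irreducible variety of dimension $\sum_it_i(a_i-t_i)$.
\item Let $K$ be a $\nu$-stable subspace of type $(b_i)$, with $b_i\leq t_i$ for all $i$, and let $E$ be any subspace of $V$. Then $\dim(U+E)\geq\dim(K+E)$ on a dense open subset of that variety.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ have type $(t_i)$. The variety is the image of the non-empty open set of injective maps in $\Hom_{k[x]}(T,V)$, and the fibres are free orbits of $\mathrm{Aut}_{k[x]}(T)$. This gives (1). The maps whose image $U$ satisfies the inequality in (2) form an open set. It is not empty, because $T$ maps onto $K$, so it contains injective maps.
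\end{proof}

The next argument is that of the regularity lemma of \cite{IQS}.

\begin{lemma}\label{L:divisible}
Let $\mathfrak m$ be a subspace of $\End_k(V)$ and $i,m\geq1$. The maximal rank of $\nu^i$ on $V^m$, for $\nu\in M_m(\mathfrak m)$, is divisible by $m$.
\end{lemma}

\begin{proof}
Choose a basis $r_1,\ldots,r_p$ of $\mathfrak m$ and $m\times m$ matrices $\xi_1,\ldots,\xi_p$ whose entries are independent indeterminates, generating a field $L$ over $k$. The maximal rank is the rank over $L$ of $(\sum_jr_j\otimes\xi_j)^i$. This is a block matrix with blocks in the algebra of generic matrices $k\langle\xi_1,\ldots,\xi_p\rangle$. By Amitsur's theorem \cite{A}, this algebra is contained in a division subring of $M_m(L)$. Gaussian elimination over that division ring gives a block diagonal matrix whose blocks are $1_m$ or $0$.
\end{proof}

\begin{definition}\label{D:few}
Let $V$ be a module over an algebra $R$. For each $m\geq1$, let $\mathcal A_m$ be a $\GL_m(R)$-stable constructible set of subspaces of $V^m$. We say that $(\mathcal A_m)$ has \emph{few parameters} if there are a constant $c$, varieties $\Sigma_m$ with $\dim\Sigma_m\leq cm$, and constructible relations $\mathcal I_m\subseteq\mathcal A_m\times\Sigma_m$ such that:
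\begin{enumerate}
\item every member of $\mathcal A_m$ is related to some point of $\Sigma_m$;
\item any two members related to the same point lie in the same $\GL_m(R)$-orbit.
\end{enumerate}
\end{definition}

\begin{proposition}\label{P:half}
Let $V$ be an $R$-module, $E$ a submodule and $K$ a subspace of $V$. Assume the following.
\begin{enumerate}
\item Every $r\in R$ with $rK\subseteq K$ has at most one eigenvalue on $V$.
\item The sets $\mathcal A_m=\{U\subseteq V^m\mid\dim(U+E^m)\geq m\dim(K+E)\}$ have few parameters.
\end{enumerate}
Then $\dim V-2\dim K\leq4$. If $E=V$, then $|\dim V-2\dim K|\leq4$.
\end{proposition}

\begin{proof}
We can assume that $V\neq0$ and replace $R$ by its image in $\End_k(V)$. Fix an even number $m>4c$, with $c$ as in (\ref{D:few}). Make $G=\GL_m(R)$ and
$$\mathcal Z=\{(\nu,U)\in M_m(R)\times\mathcal A_m\mid\nu U\subseteq U\}.$$

\noindent\emph{Step 1: We have $\dim\mathcal Z\leq\dim G+cm$.}
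\medskip

The members of $\mathcal A_m$ whose orbit has dimension $e$ form a constructible set. The part of $\mathcal I_m$ lying over this set projects onto it, and has fibres of dimension at most $e$ over $\Sigma_m$. So the set has dimension at most $e+cm$. For each of its members $U$, the algebra $\{\nu\mid\nu U\subseteq U\}$ has the stabilizer of $U$ as its group of units, so its dimension is $\dim G-e$. Adding up, we get the bound.

\medskip
\noindent\emph{Step 2: A large set of nilpotent operators.}
\medskip

By (1), the algebra $R_K=\{r\in R\mid rK\subseteq K\}$ is local. Let $\mathfrak m$ be its radical. The elements of $M_m(\mathfrak m)$ are nilpotent. Let $\Omega\subseteq M_m(\mathfrak m)$ be the dense open set where all the powers have maximal rank, both on $V^m$ and on $K^m$. By (\ref{L:divisible}), the elements of $\Omega$ have type $(ma_i)$ on $V^m$ and type $(mb_i)$ on $K^m$, for some \emph{integers} $a_i\geq b_i$ with
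$$\textstyle\sum_ia_i=\dim V,\qquad\sum_ib_i=\dim K.$$
The stabilizer of $K^m$ in $G$ is $\GL_m(R_K)$, and it preserves $\Omega$ under conjugation. Hence the set $G\cdot(\Omega\times\{K^m\})$ has dimension
$$(\dim G-m^2\dim R_K)+m^2\dim\mathfrak m=\dim G-m^2.$$
Let $\mathcal N$ be its projection to $M_m(R)$. The fibre over $\nu$ consists of $\nu$-stable subspaces of type $(mb_i)$. From (\ref{L:stable})(1) we get
$$\dim\mathcal N\geq\dim G-m^2-m^2\textstyle\sum_ib_i(a_i-b_i).$$

\noindent\emph{Step 3: Changing the subspace.}
\medskip

Make $t_i=m\max\{b_i,a_i/2\}$. This is a type, and $mb_i\leq t_i\leq ma_i$. By (\ref{L:stable}), the fibre of $\mathcal Z$ over each point of $\Omega$, and hence over each point of $\mathcal N$, has dimension at least $\sum_it_i(ma_i-t_i)$. Therefore,
$$\dim\mathcal Z\geq\dim G-m^2+\frac{m^2}{4}\sum_{a_i>2b_i}(a_i-2b_i)^2.$$
By Step 1, the last sum is at most $4+4c/m<5$. The numbers $a_i-2b_i$ are integers, so
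$$\dim V-2\dim K=\sum_i(a_i-2b_i)\leq\sum_{a_i>2b_i}(a_i-2b_i)^2\leq4.$$
If $E=V$, then $\mathcal A_m$ contains all the subspaces, and we can take $t_i=ma_i/2$ for all $i$. This gives $\sum_i(a_i-2b_i)^2\leq4$, and the second assertion follows.
\end{proof}

\section{The subspace problem of a simple quotient}

\begin{definition}\label{D:separated}
Let $\pi:Z\to S$ be an epimorphism from an indecomposable $Z\in\C$ onto a simple $\Lambda$-module. Let $\rho:C\to Z$ be a right $\C$-approximation of $\Ker\pi$ followed by the inclusion. Its image is $\Ker\pi$. If $\C=\Lmod$, we take $C=\Ker\pi$. For $M\in\C$, make
$$\Phi(M)=\pi\Hom_\Lambda(M,Z)\subseteq\Hom_\Lambda(M,S),\qquad\varphi(M)=\dim\Phi(M),$$
$$F(M)=\Ker\big(\rho^*:\Ext^1_\Lambda(Z,M)\to\Ext^1_\Lambda(C,M)\big).$$
Thus $\varphi(M)=[M,Z]-[M,\Ker\pi]$. We call $\pi$ \emph{separated} if $\Phi(C)=0$.
\end{definition}

In this section $\pi$ is always separated. Then $\pi g\rho=0$ for every $g\in\End_\Lambda(Z)$, so $\pi g$ is a multiple of $\pi$ and
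\begin{equation}\label{E:end}
\End_\Lambda(Z)=k\,1_Z+\rho\Hom_\Lambda(Z,C).
\end{equation}
We write $g\xi$ for the push-out of an extension class $\xi$ along $g$. If $\C=\Lmod$, then $F(M)$ is the image of $\pi^*:\Ext^1_\Lambda(S,M)\to\Ext^1_\Lambda(Z,M)$.

\begin{lemma}\label{L:dual}
For every indecomposable $X\in\C$, we have $\dim F(X)=\varphi(\tau^{-1}X)$.
\end{lemma}

\begin{proof}
By (\ref{R:known})(1), the space $F(X)$ is dual to the cokernel of the map $\underline{\Hom}_\Lambda(\tau^{-1}X,\rho)$. Since $\tau^{-1}X$ has no non-zero projective summand, a map $\tau^{-1}X\to Z$ which factors through a projective has its image in $\rad Z$, so it factors through $\rho$. Hence the cokernel is $\Phi(\tau^{-1}X)$.
\end{proof}

\begin{definition}
Given $Y\in\C$ and a subspace $U\subseteq F(Y)$, the inclusion of $U$ in $\Ext^1_\Lambda(Z,Y)$ defines an exact sequence in $\C$
$$0\longrightarrow Y\longrightarrow N(U)\stackrel{p}{\longrightarrow}Z\otimes U\longrightarrow0.$$
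A morphism $g:Y\to M$ extends to $N(U)$ iff $gU=0$. Since $U\subseteq F(Y)$, the map $\rho\otimes1:C\otimes U\to Z\otimes U$ factors through $p$. We call $U$ \emph{recognizable} if every $g:Y\to Z$ with $gU=0$ satisfies $\pi g=0$.
\end{definition}

\begin{lemma}\label{L:recognize}
If $U,U'\subseteq F(Y)$ are recognizable and $N(U)\cong N(U')$, then some automorphism of $Y$ maps $U'$ onto $U$.
\end{lemma}

\begin{proof}
Identify both modules with a module $N$, and let $p$ and $p'$ be the two projections. For $h:N\to Z$, the map $\pi h$ vanishes on $\Ker p$, so $\pi h=fp$ for some $f:Z\otimes U\to S$. Since $\rho\otimes1$ factors through $p$ and $\Phi(C)=0$, we get $f(\rho\otimes1)=0$. Thus $f$ factors through $\pi\otimes1$. It follows that the kernel of $(\pi\otimes1)p$ is the intersection of the kernels of the elements of $\Phi(N)$. The same holds for $p'$.

So we can identify the vector spaces $U$ and $U'$ in such a way that $p-p'$ has its image in $\Ker\pi\otimes U$. Then $p-p'$ factors through $\rho\otimes1$, hence through both $p$ and $p'$. Thus $p'=pa$ and $p=p'b$, for some $a,b$ in $B=\End_\Lambda(N)$. The right ideal $I=\{x\in B\mid px=0\}$ contains $1-ab$, so $aB+I=B$. Since $B$ is finite-dimensional, the coset $a+I$ contains a unit. This unit gives an isomorphism between the two exact sequences which is the identity on $Z\otimes U$. Its restriction to $Y$ is the wanted automorphism.
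\end{proof}

\begin{lemma}\label{L:cut}
Let $X\in\C$ be indecomposable, with $X\not\cong Z$. There are $Y\in\C$ and a recognizable subspace $K\subseteq F(Y)$ such that:
\begin{enumerate}
\item $\dim K=\varphi(X)$ and $N(K)\cong X\oplus(C\otimes K)$;
\item the inclusion of $Y$ induces an injection $F(Y)/K\to F(N(K))$, which is bijective if $F(Z)=0$;
\item if $D$ is a subfunctor of $F$ with $D(C)=0$, then every $r\in\End_\Lambda(Y)$ with $rK\subseteq K$ has at most one eigenvalue on $K+D(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Make $K=\Phi(X)^*$. The canonical epimorphism $X\to S\otimes K$ lifts to a map $q:X\to Z\otimes K$. Then
$$p=(q,\rho\otimes1):N=X\oplus(C\otimes K)\longrightarrow Z\otimes K$$
is surjective, so $Y=\Ker p$ belongs to $\C$. The class of this extension is a linear map $K\to F(Y)$. If it were not injective, $Z$ would be a summand of $N$. This is impossible, since $X\not\cong Z$ and $\Phi(C)=0$. So we regard $K$ as a subspace of $F(Y)$, and $N=N(K)$. The components of $(\pi\otimes1)p$ form a basis of $\Phi(N)\cong\Phi(X)$. They vanish on $Y$, so $K$ is recognizable.

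(2): Consider the exact sequence
$$\End_\Lambda(Z)\otimes K\to\Ext^1_\Lambda(Z,Y)\to\Ext^1_\Lambda(Z,N)\to\Ext^1_\Lambda(Z,Z)\otimes K.$$
By (\ref{E:end}), the image of the first map is $K$, and the injectivity follows. If $F(Z)=0$, each element of $F(N)$ comes from some $\eta\in\Ext^1_\Lambda(Z,Y)$. As $\Phi(C)=0$, every map $C\to Z\otimes K$ factors through $\rho\otimes1$, hence through $p$. Thus $\Ext^1_\Lambda(C,Y)\to\Ext^1_\Lambda(C,N)$ is injective, and $\eta\in F(Y)$.

(3): The map $r$ extends to $\tilde r\in\End_\Lambda(N)$ with $p\tilde r=(1\otimes r|_K)p$. The component $X\to X$ of $\tilde r$ is the sum of a scalar $\lambda$ and a nilpotent map. The functors $\Phi$ and $D$ vanish on $C$, so $\lambda$ is the only possible eigenvalue of $\tilde r$ on $\Phi(N)=K^*$ and on $D(N)$. By (2), the space $(K+D(Y))/K$ embeds in $D(N)$.
\end{proof}

\begin{remark}\label{R:families}
Assume that $\C$ is tame. Taking direct sums of the families in (\ref{D:C}), we obtain for each $d$ a variety $\Sigma$, not necessarily connected, of dimension at most $d$, and an algebraic family $(M_\sigma)_{\sigma\in\Sigma}$ which contains every module of $\C$ of dimension at most $d$, up to isomorphism. For $U\subseteq F(Y)^m=F(Y^m)$, we have
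$$\dim N(U)\leq m(\dim Y+\dim Z\dim F(Y)).$$
We write $\Sigma_m$ for the variety associated to this bound. The module $N(U)$ depends algebraically on a basis of $U$, so the condition $N(U)\cong M_\sigma$ is constructible in $(U,\sigma)$.
\end{remark}

\begin{proposition}\label{P:rigid}
Assume that $\C$ is tame and $F(Z)=F(C)=0$. Then every indecomposable $X\in\C$ satisfies
$$|\varphi(\tau^{-1}X)-\varphi(X)|\leq4.$$
If $\C=\Lmod$, the two vanishing conditions hold whenever $\Ext^1_\Lambda(S,Z)=0$.
\end{proposition}

\begin{proof}
For $X\cong Z$, the two numbers are $0$ and $1$. Otherwise, take $Y$ and $K$ as in (\ref{L:cut}). Every $g:Y\to Z$ has $gK\subseteq F(Z)=0$, so $\pi g=0$. Hence every subspace of $F(Y^m)$ is recognizable.

We apply (\ref{P:half}) with $R=\End_\Lambda(Y)$ and $V=E=F(Y)$. Its first hypothesis is (\ref{L:cut})(3), for $D=F$. The second follows from (\ref{L:recognize}), using the relation $N(U)\cong M_\sigma$ of (\ref{R:families}). So $|\dim F(Y)/K-\dim K|\leq4$. Finally, we have $F(Y)/K\cong F(N(K))\cong F(X)$, and we use (\ref{L:dual}).

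If $\C=\Lmod$ and $\Ext^1_\Lambda(S,Z)=0$, then $F(Z)=0$. Moreover, $\Ext^1_\Lambda(S,C)$ is spanned by the class of $0\to C\to Z\to S\to0$, which is killed by $\pi^*$. So $F(C)=0$.
\end{proof}

When $S$ has self-extensions, some subspaces are not recognizable. The following result will deal with this. Notice that the projection of a uniserial module onto its top is separated, by comparison of lengths.

\begin{proposition}\label{P:uniserial}
Assume that $\C=\Lmod$ is tame. Let $Z'$ be uniserial of length at least two, with top $S$, and make $Z=Z'/\soc Z'$. Let $\varphi$ and $\varphi'$ be associated to the projections $\pi:Z\to S$ and $\pi':Z'\to S$, and make $\psi=\varphi-\varphi'$. Then every indecomposable $X$ satisfies
$$\psi(\tau^{-1}X)\leq\psi(X)+4.$$
\end{proposition}

\begin{proof}
We use primes for the data associated to $\pi'$. Thus $C'=\rad Z'$ has the same length as $Z$, and $C=C'/\soc C'$. We have $\Phi'\subseteq\Phi$, so $\psi\geq0$. Let $\zeta\in F(C')$ be the pull-back along $\pi$ of $0\to C'\to Z'\to S\to0$. It is not zero, since $Z$ does not map onto $Z'$. Consider the subfunctor
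$$D(M)=\Hom_\Lambda(C',M)\,\zeta\subseteq F(M).$$
Both $F(M)$ and $F'(M)$ are quotients of $\Ext^1_\Lambda(S,M)$, and $D(M)$ is the kernel of the surjection $F(M)\to F'(M)$. By (\ref{L:dual}), we have $\dim D(X)=\psi(\tau^{-1}X)$.

A non-injective map $C'\to M$ factors through $C'\to C$, which kills $\zeta$. Hence
$$D(C)=0,\qquad D(C')=k\zeta,\qquad D(Z)=0\ \text{ unless }Z\cong C'.$$
In particular, the statement is trivial if $X$ is isomorphic to $Z$ or to $C'$. We exclude these cases and take $Y$ and $K$ from the proof of (\ref{L:cut}). There, $N(K)$ is the fibre product of $X$ and $Z\otimes K$ over $S\otimes K$. So we can identify $Y$ with the kernel of $X\to S\otimes K$, and then $K$ consists of the pull-backs along $\pi$ of the classes defining $0\to Y\to X\to S\otimes K\to0$. Make
$$V=K+D(Y),\qquad R=\{r\in\End_\Lambda(Y)\mid rV\subseteq V\},$$
$$H=\{g:Y\to C'\mid gK\subseteq k\zeta\}=\{g:Y\to C'\mid gV\subseteq k\zeta\}.$$
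Each $g\in H$ defines a linear form $\chi_g$ on $V$ by $gv=\chi_g(v)\zeta$. Let $V_0$ be the common kernel of these forms, and $K_0=K\cap V_0$. Since $HR\subseteq H$, the space $V_0$ is an $R$-submodule of $V$.

\medskip
\noindent\emph{Step 1: We have $V=K+V_0$, $\dim K_0\leq\psi(X)$ and $\dim D(X)\leq\dim V/K$.}
\medskip

For the first assertion, we must show that $gK=0$ implies $gD(Y)=0$, for $g\in H$. Otherwise, $gu$ is invertible for some $u:C'\to Y$. As $g$ extends to $N(K)$, the module $C'$ is a summand of $X\oplus(C\otimes K)$, which is impossible.

An element $f\in\Phi'(X)\subseteq\Phi(X)=K^*$ lifts to a map $X\to Z'$. Its restriction $g:Y\to C'$ satisfies $g\kappa=f(\kappa)\zeta$, for $\kappa\in K$. So $g\in H$ and $f$ vanishes on $K_0$. This gives the second assertion.

Every map $C'\to X$ has its image in $Y$. Indeed, otherwise some composition $C'\to X\to Z$ is surjective, hence bijective, and $X\cong Z$. So $D(Y)$ maps onto $D(X)$. Since $K$ maps to zero in $F(X)$, we get the third assertion.

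\medskip
\noindent\emph{Step 2: Every $r\in R$ with $rK_0\subseteq K_0$ has at most one eigenvalue on $V_0$.}
\medskip

For $g\in H$ and $u:C'\to Y$, the element $ug\in R$ acts on $V$ by $v\mapsto\chi_g(v)\,u\zeta$. So every linear map $V\to D(Y)$ vanishing on $V_0$ is induced by an element of $R$. We have $K/K_0\cong V/V_0$, and $D(Y)$ maps onto $V/K$. Hence we can choose $a\in R$, vanishing on $V_0$, which induces the same map $K/K_0\to V/K$ as $r$. Then $r-a$ preserves $K$ and agrees with $r$ on $V_0$. Now apply (\ref{L:cut})(3).

\medskip
\noindent\emph{Step 3: A subspace $U\subseteq V^m\subseteq F(Y^m)$ is recognizable if}
\begin{equation}\label{E:full}
U+D(Y)^m=V^m=U+V_0^m.
\end{equation}

Let $g:Y^m\to Z$ satisfy $gU=0$. Then $gV^m\subseteq D(Z)$. If $D(Z)\neq0$, we identify $Z$ with $C'$; then the components of $g$ belong to $H$, and $gV_0^m=0$. In either case we get $gV^m=0$. So each component of $g$ kills $K$. As $K$ is recognizable, $\pi g=0$.

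\medskip
\noindent\emph{Step 4: Application of (\ref{P:half}) to $K_0\subseteq V_0$, with $E=V_0\cap D(Y)$.}
\medskip

Take $U_0\subseteq V_0^m$ with $\dim(U_0+E^m)\geq m\dim(K_0+E)$. The image of $U_0$ in $(V/D(Y))^m$ is at least as large in dimension as that of $K_0^m$. So the codimension of $U_0+D(Y)^m$ in $V^m$ is at most $m\dim K/K_0=m\dim V/V_0$. Adding to $U_0$ a general complement of $V_0^m$ in $V^m$, we obtain a subspace $U$ which satisfies (\ref{E:full}) and $U\cap V_0^m=U_0$.

Relate $U_0$ to $\sigma\in\Sigma_m$ if some $U$ with these properties has $N(U)\cong M_\sigma$. This relation is constructible, and every $U_0$ is related to some point. Suppose that $U_0$ and $U_0'$ are related to the same point, by means of $U$ and $U'$. By Step 3 and (\ref{L:recognize}), an automorphism of $Y^m$ maps $U'$ onto $U$. It preserves $D(Y)^m$, hence also $V^m$, by (\ref{E:full}). So it belongs to $\GL_m(R)$ and maps $U_0'$ onto $U_0$.

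Thus both hypotheses of (\ref{P:half}) hold. With Step 1, we obtain
$$\psi(\tau^{-1}X)\leq\dim V/K=\dim V_0-\dim K_0\leq\dim K_0+4\leq\psi(X)+4.$$
\end{proof}

\section{Bounds for the translation}

\begin{theorem}\label{T:delta}
Let $\Lambda$ be quasi-hereditary, with $\C=\FD$ tame. Denote by $\varphi_i(M)$ the largest $r$ such that $\Delta_i^r$ is a quotient of $M$. Then
$$|\varphi_i(\tau^{-1}X)-\varphi_i(X)|\leq4$$
for every $i\in\mathcal P$ and every indecomposable $X\in\FD$.
\end{theorem}

\begin{proof}
The function $\varphi_i$ is associated to the projection $\pi$ of $Z=\Delta_i$ onto its top. The module $\rad\Delta_i$ is a module over the quasi-hereditary quotient $\Lambda'$ of $\Lambda$ whose standard modules are the $\Delta_j$ with $j<i$. Let $C\to\rad\Delta_i$ be a right approximation by $\Delta$-filtered $\Lambda'$-modules. It is also a right $\FD$-approximation, because $\Lambda'\otimes_\Lambda M$ is $\Delta$-filtered whenever $M$ is. The composition factors of $C$ have indices smaller than $i$, so $\pi$ is separated. Moreover, $\Ext^1_\Lambda(\Delta_i,-)$ vanishes on the modules whose composition factors have indices at most $i$. Thus $F(Z)=F(C)=0$, and (\ref{P:rigid}) applies.
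\end{proof}

\begin{theorem}\label{T:top}
Let $\C=\Lmod$ be tame, and let $S$ be a simple module with $[S,S]^1\leq1$. Let $\ell$ be the largest length of a uniserial module with all its composition factors isomorphic to $S$. Then every indecomposable $X$ satisfies
$$[\tau^{-1}X,S]\leq[X,S]+4\ell.$$
If $[S,S]^1=0$, then $\big|\,[\tau^{-1}X,S]-[X,S]\,\big|\leq4$.
\end{theorem}

\begin{proof}
The modules with all their composition factors isomorphic to $S$ form the module category of $k[x]/(x^\ell)$. Let $Z_j$ be the indecomposable one of length $j$, and let $\varphi_j$ be associated to $Z_j\to S$. Then
$$[-,S]=\varphi_1=(\varphi_1-\varphi_2)+\cdots+(\varphi_{\ell-1}-\varphi_\ell)+\varphi_\ell.$$
We apply (\ref{P:uniserial}) to each difference. Since $\Ext^1_\Lambda(S,Z_\ell)=0$, we can apply (\ref{P:rigid}) to $\varphi_\ell$. If $[S,S]^1=0$, then $\ell=1$ and only this last term appears.
\end{proof}

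\begin{remark}\label{R:loops}
If $\Lambda$ is tame, so is $\Lambda/\rad^2\Lambda$, and the separated quiver of $\Lambda$ is a union of Dynkin and Euclidean quivers. Hence a vertex with at least two loops has exactly two, and no other arrow starts or ends there. So (\ref{T:top}) applies to every simple module of a connected tame algebra, unless the algebra is local with two generators.
\end{remark}

Recall that a local algebra is \emph{biserial} if its radical, on either side, is the sum of two uniserial modules whose intersection has length at most one.

\begin{lemma}\label{L:local}
Let $\Lambda$ be a tame local algebra with two generators and radical $J$. If $\Lambda$ is not self-injective, there is an ideal $\mathfrak s$ with $J\mathfrak s=\mathfrak sJ=0$ such that $\Lambda/\mathfrak s$ is biserial.
\end{lemma}

\begin{proof}
By Ringel's classification \cite{R1}, $\Lambda$ is a quotient of a member of one of nine families of complete local algebras. For seven of these families, the relations say that $J$ has two pairs of generators $x,y$ and $a,b$ with $ax=by=0$. Any algebra with this property is biserial, by the main theorem of \cite{VC}, and we take $\mathfrak s=0$. For the other two, $J$ has generators $x,y$ with
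$$x^2=(yx)^ny,\qquad y^2=\varepsilon(xy)^nx,\qquad\text{where }n\geq1\text{ and }\varepsilon\in\{0,1\}.$$
Substituting twice, we get $x^2y\in Jx^2yJ$ and $y^2x\in Jy^2xJ$, so both elements vanish. It follows that
$$yx^2=xy^2=0,\quad x^3=(xy)^{n+1}=(yx)^{n+1},\quad y^3=\varepsilon x^3,\quad Jx^3=0.$$
So $\Lambda$ is spanned by $x^3$ and the alternating words of length at most $2n+1$. Suppose that $x^3\neq0$. Given an element outside $kx^3$, choose a shortest word occurring in it, and multiply on the left by the word which completes it to an alternating word of length $2n+2$. The product is a non-zero multiple of $x^3$. Then $\Lambda$ has simple socle and is self-injective, which is excluded. Hence $x^3=0$, and $\mathfrak s=kx^2+ky^2$ is annihilated by $J$ on both sides. In $\Lambda/\mathfrak s$ we have $x^2=y^2=0$, so this algebra is biserial.
\end{proof}

\begin{definition}\label{D:gauge}
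A \emph{gauge} for $\C$ is an integral linear combination $\gamma$ of functions $[-,W]$, with $W\in\C$, for which there is a constant $c$ such that every indecomposable $X\in\C$ satisfies
$$\gamma(\tau^{-1}X)\leq\gamma(X)+c\qquad\text{and}\qquad\dim X\leq c\,(\gamma(X)+1).$$
\end{definition}

A function $[-,W]$ is additive on each almost split sequence whose first term is not a summand of $W$. So a gauge is additive on all but finitely many almost split sequences.

\begin{proposition}\label{P:gauge}
Let $\C$ be tame. If $\C=\Lmod$, assume that $\Lambda$ is connected and is not a self-injective local algebra with two generators. Then $\C$ has a gauge.
\end{proposition}

\begin{proof}
By (\ref{R:loops}), there are three cases.

\medskip
\noindent\emph{Case 1: $\C=\FD$.}
\medskip

Make $\gamma=\sum_i\varphi_i$, where $\varphi_i=[-,\Delta_i]-[-,\rad\Delta_i]$. As $\Lambda$ has finite global dimension, successive right approximations give a finite resolution of $\rad\Delta_i$ by modules of $\C$, which remains exact under $\Hom_\Lambda(M,-)$, for $M\in\C$. So $\gamma$ has the required form. The first inequality follows from (\ref{T:delta}).

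Let $m_i$ be the multiplicity of $\Delta_i$ in $X$. There is a quotient $X_i$ of $X$ with an exact sequence $0\to\Delta_i^{m_i}\to X_i\to X_i'\to0$, where $X_i'$ is filtered by the factors $\Delta_j$ of $X$ with $j<i$. Its class is an $m_i$-tuple of elements of $\Ext^1_\Lambda(X_i',\Delta_i)$. So at least $m_i-[X_i',\Delta_i]^1$ copies of $\Delta_i$ split off from $X_i$, and
$$m_i\leq\varphi_i(X)+\textstyle\sum_{j<i}m_j[\Delta_j,\Delta_i]^1.$$
The second inequality follows by induction on $i$.

\medskip
\noindent\emph{Case 2: $\C=\Lmod$, and $[S,S]^1\leq1$ for every simple module $S$.}
\medskip

Make $\gamma=\sum_S[-,S]$. We use (\ref{T:top}) and the bound $\dim X\leq\gamma(X)\dim\Lambda$.

\medskip
\noindent\emph{Case 3: $\C=\Lmod$, and $\Lambda$ is as in (\ref{L:local}).}
\medskip

Let $S$ be the simple module. Choose left ideals $L_1,L_2\supseteq\mathfrak s$ with $L_1+L_2=J$ and each $L_i/\mathfrak s$ uniserial, such that $L=L_1\cap L_2$ satisfies $\dim L/\mathfrak s\leq1$. The modules $\Lambda/L_i$ are uniserial. Let $\Phi_i$ and $\varphi_i$ be associated to $\Lambda/L_i\to S$, and make $\psi_i=[-,S]-\varphi_i$. Fix a basis $s_1,\ldots,s_e$ of $\mathfrak s$ and define
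$$\gamma(X)=\psi_1(X)+\psi_2(X)+\textstyle\sum_j\dim s_jX.$$

Each $\psi_i$ is a sum of functions to which (\ref{P:uniserial}) applies. Given $0\neq s\in\mathfrak s$, consider the indecomposable injective $Z=\Lambda^*$ and the map $\pi:Z\to S$ given by $\pi(z)=z(s)$. It is a morphism, because $sJ=0$. Using $\Hom_\Lambda(M,Z)\cong M^*$, we get $\Phi(M)\cong(sM)^*$. Since $Js=0$, we have $s\Ker\pi=0$, so $\pi$ is separated. Hence (\ref{P:rigid}) applies to the function $\dim sX$. So $\gamma$ has the required form and satisfies the first inequality.

For the second one, make $\lambda=\dim\Lambda$, $t=[X,S]$ and $u=\dim(\Phi_1(X)\cap\Phi_2(X))$. Then $t-u\leq\psi_1(X)+\psi_2(X)$. Since $\Lambda/L$ is the fibre product of $\Lambda/L_1$ and $\Lambda/L_2$ over $S$, there is an epimorphism $q:X\to(\Lambda/L)^u$. Choose generators $x_1,\ldots,x_t$ of $X$ such that $q$ maps the first $u$ to the standard generators and the others to zero. Then
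$$X'=\mathfrak sX+\textstyle\sum_{j>u}\Lambda x_j$$
lies in $\Ker q$, and $\dim X'\leq\lambda\gamma(X)$. We have $X/X'\cong\Lambda^u/L'$, with $\mathfrak s^u\subseteq L'\subseteq L^u$. As $\dim L/\mathfrak s\leq1$, a change of basis with scalar coefficients shows that $X/X'$ is a direct sum of $u$ modules, each isomorphic to $\Lambda/\mathfrak s$ or to $\Lambda/L$.

Each of these two modules $W$ has $[W,X']^1\leq\lambda\dim X'$. If its multiplicity exceeds this number, a copy of $W$ splits off from $X$, and $t=1$. Otherwise $u\leq2\lambda^2\gamma(X)$. In both cases, $\dim X\leq\lambda t\leq\lambda(1+\gamma(X)+2\lambda^2\gamma(X))$.
\end{proof}

\begin{remark}\label{R:selfinjective}
Let $\Lambda$ be a tame self-injective local algebra with two generators. Then $\overline\Lambda=\Lambda/\soc\Lambda$ is tame and has a two-dimensional socle, so its module category has a gauge. The almost split sequences of $\overline\Lambda$ are exactly those of $\Lambda$ except one, namely the sequence from $\rad\Lambda$ to $\overline\Lambda$, which has $\Lambda$ as a summand of its middle term. This is the usual rejection of a projective-injective module.
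\end{remark}

\section{The regular components}

\begin{theorem}\label{T:growth}
If $\C$ is tame, there is a constant $c$ such that
$$\dim\tau^nX\leq c\,(\dim X+|n|)$$
for every indecomposable $X\in\C$ and every $n\in\ZZ$.
\end{theorem}

\begin{proof}
A gauge is bounded above by a multiple of the dimension. So, if $\C$ has a gauge, the statement for $n\leq0$ follows from (\ref{D:gauge}). For $\FD$, the bound in (\ref{T:delta}) is two-sided, and we get the statement for all $n$.

For $\Lmod$, we can assume that $\Lambda$ is connected and, passing to the opposite algebra if necessary, that $n\leq0$. Only the situation of (\ref{R:selfinjective}) remains. There, for $X$ non-projective, $\tau^nX$ is obtained from $X$ or from $\overline\Lambda$ by at most $|n|$ inverse translations of $\overline\Lambda$. So the bound for $\overline\Lambda$ gives one for $\Lambda$.
\end{proof}

The next statement concerns only one half of a translation quiver $\ZZ Q$. So it applies also to parts of components which are not regular.

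\begin{proposition}\label{P:NQ}
Let $\C$ be tame and let $Q$ be a connected locally finite quiver without oriented cycles. Assume that $X_{n,v}$, for $n\geq0$ and $v$ a vertex of $Q$, are pairwise non-isomorphic indecomposables of $\C$, with almost split sequences
$$0\to X_{n,v}\to\bigoplus_{v\to w}X_{n,w}\oplus\bigoplus_{w\to v}X_{n+1,w}\to X_{n+1,v}\to0.$$
Then the underlying graph of $Q$ is Euclidean, $A_\infty^\infty$ or $D_\infty$.
\end{proposition}

\begin{proof}
If $\C=\Lmod$, all these modules lie in one block, and none of them is injective. So, by (\ref{P:gauge}) and (\ref{R:selfinjective}), we can assume that $\C$ has a gauge $\gamma$, with constant $c$. Make $d_{n,v}=\dim X_{n,v}$. By (\ref{R:known})(2), for each $v$,
\begin{equation}\label{E:infinity}
d_{n,v}\to\infty\quad\text{as }n\to\infty.
\end{equation}

\noindent\emph{Step 1: Every finite connected full subquiver $Q'$ of $Q$ is Dynkin or Euclidean.}
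\medskip

By (\ref{T:growth}), the series $f_v(z)=\sum_nd_{n,v}z^n$ converges for $0<z<1$. It tends to infinity as $z\to1$. For $v$ in $Q'$, the exact sequences give
$$f_v(z)+\frac{f_v(z)-d_{0,v}}{z}\geq\sum_{v\to w}f_w(z)+\sum_{w\to v}\frac{f_w(z)-d_{0,w}}{z},$$
where the sums run over the arrows of $Q'$. Divide by $\sum_{w\in Q'}f_w(z)$, and let $z$ tend to $1$ along a sequence on which the quotients converge. We obtain numbers $y_v\geq0$, with sum $1$, such that $2y_v\geq\sum_{v\to w}y_w+\sum_{w\to v}y_w$. They are positive, because $Q'$ is connected. A finite connected graph with such a subadditive function is Dynkin or Euclidean, see \cite{HPR}.

It follows that $Q$ is Dynkin, Euclidean, $A_\infty$, $A_\infty^\infty$ or $D_\infty$.

\medskip
\noindent\emph{Step 2: The quiver $Q$ is not Dynkin.}
\medskip

For finite $Q$, the vector $(d_{n+1,v})_v$ is obtained from $(d_{n,v})_v$ by a fixed Coxeter transformation of $Q$. In the Dynkin case it has finite order, which contradicts (\ref{E:infinity}).

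\medskip
\noindent\emph{Step 3: The quiver $Q$ is not of type $A_\infty$.}
\medskip

Otherwise, the given modules form a subquiver of $\ZZ A_\infty$ closed under successors. Make $X_n=X_{n,v}$, where $v$ is the end vertex of $Q$. Let $X_n=X_n[1]\to X_n[2]\to\cdots$ be the infinite sectional path starting at $X_n$, and $X_n[0]=0$. We have the almost split sequences
$$0\to X_n[l]\to X_n[l+1]\oplus X_{n+1}[l-1]\to X_{n+1}[l]\to0.$$
There is $n_0$ such that $\gamma$ is additive on all of those with $n\geq n_0$. By induction on $l$, we get $\gamma(X_n[l])=\sum_{j=n}^{n+l-1}\gamma(X_j)$, for $n\geq n_0$. Therefore, for every $l\geq1$,
$$\gamma(X_{n_0+l})-\gamma(X_{n_0})=\gamma(\tau^{-1}X_{n_0}[l])-\gamma(X_{n_0}[l])\leq c.$$
So $\gamma(X_n)$ is bounded above, and hence so is $\dim X_n$. This contradicts (\ref{E:infinity}).
\end{proof}

\begin{theorem}\label{T:main}
Let $\Lambda$ be a finite-dimensional algebra over an algebraically closed field. Let $\C=\Lmod$, or let $\Lambda$ be quasi-hereditary and $\C=\FD$. If $\C$ is tame, then every regular component of its Auslander--Reiten quiver is a stable tube or has the form $\ZZ A_\infty^\infty$ or $\ZZ D_\infty$. In particular, all but finitely many components have one of these shapes.
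\end{theorem}

\begin{proof}
By (\ref{R:known})(3), a regular component which is not a tube has the form $\ZZ Q$. By (\ref{P:NQ}), we only have to exclude that $Q$ is Euclidean. In that case, the Coxeter transformation $\theta$ of $Q$ satisfies $(\theta^h-1)^2=0$, for some $h\geq1$. So, for $X$ in the component, $n\mapsto\dim\tau^{nh}X$ is an affine function on $\ZZ$. Being positive, it is constant. This contradicts (\ref{R:known})(2).
\end{proof}

\begin{corollary}
If the Auslander--Reiten quiver of $\C$ has a component $\ZZ Q$, where $Q$ is not of type $A_\infty^\infty$ or $D_\infty$, then $\C$ is wild. In particular, every algebra with a component $\ZZ A_\infty$ is wild.
\end{corollary}

\begin{example}
The list in (\ref{T:main}) cannot be shortened. Stable tubes of every rank occur for hereditary algebras of type $\widetilde A_n$. In characteristic two, components $\ZZ A_\infty^\infty$ occur for the group algebras of the non-abelian dihedral $2$-groups, and components $\ZZ D_\infty$ occur for those of the semidihedral groups, see \cite{BR} and \cite{E1}.

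The converse of (\ref{T:main}) fails. The preprojective algebra of type $A_6$ is wild, but all its non-projective indecomposables are $\tau$-periodic, so its regular components are tubes.
\end{example}

\begin{remark}
The dichotomy and the homogeneity theorem of \cite{BPS2} hold for arbitrary homological systems. We have not proved (\ref{T:main}) in that generality. If $\End_\Lambda(\Delta_i)\neq k$, the projection of $\Delta_i$ onto its top need not be separated, and the proof of (\ref{T:delta}) does not apply.
\end{remark}

\end{document}
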